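\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\mA}{\mathbb A}
\newcommand{\mP}{\mathbb P}
\newcommand{\mQ}{\mathbb Q}

\begin{document}
\title[Nonsingular forms over Laurent series fields]{Nonsingular forms over Laurent series fields in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic zero. We prove that a nonsingular form of degree $d$ in at least $25d^5$ variables over $k\lau{x,y,z}$ has a nontrivial zero. The proof patches local zeros along lines, on a nonarchimedean space of any dimension. This reduces nonsingular forms over $k\lau{x_1,\dots,x_n}$ to arbitrary systems of forms over $k\lau{x_1,\dots,x_{n-1}}$. For $n=3$ we prove the sharp bound for these systems. The expected bound $d^3+1$ over $k\lau{x,y,z}$ is obtained only for diagonal forms.
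\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. We say that it is $T_i$ if any forms of degrees $d_1,\dots,d_r$ in more than $\sum d_j^i$ variables have a nontrivial common zero. Throughout, $k$ is algebraically closed of characteristic zero. Two facts are classical \cite{Lang,Gre}.
\begin{enumerate}
\item An extension of transcendence degree $j$ of a $T_i$ field is $T_{i+j}$. In particular $k(x_1,\dots,x_n)$ is $T_n$.
\item The iterated Laurent series field $k\lau{x_1}\cdots\lau{x_n}$ is $T_n$.
\end{enumerate}
Between these two fields lies
\[K_n=k\lau{x_1,\dots,x_n}=\operatorname{Frac}k\pow{x_1,\dots,x_n},\]
and it is an old problem whether $K_n$ is $C_n$. If one truncates the coefficients of a form, (1) provides a zero. For $n\ge2$, however, these zeros may vanish to higher and higher order at the origin without having a common factor, so one cannot pass to the limit.

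Our main result is a bound for $n=3$ that is polynomial in the degree.

\medskip\noindent\textbf{Theorem A.} (see Theorem \ref{thm:three}) Over a finite extension of $k\lau{x,y,z}$, every nonsingular form of degree $d$ in at least $25d^5$ variables has a nontrivial zero.

\medskip
This falls short of the full problem in two ways: the expected exponent is $3$, and singular forms are not covered. It follows from a statement valid in every dimension.

\medskip\noindent\textbf{Theorem B.} (see Theorem \ref{thm:reduction}) Suppose that $K_{n-1}$ is $T_i$, where $n\ge2$ and $i\ge n-1$. There is a constant $c_n$ such that, over a finite extension of $K_n$, every nonsingular form of degree $d$ in at least $c_nd^{\,i+n}$ variables has a nontrivial zero.

\medskip
To prove it, we invert the discriminant and cut the Berkovich spectrum of the resulting ring into pieces on which zeros exist. Two zeros on adjacent pieces can be patched if they are joined by lines on the common wall. Finding these lines is a problem of the same kind on a space of smaller dimension, so we can use induction.

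The hypothesis of Theorem B involves singular systems. We have not found the case $n=3$ of this hypothesis in the literature, so we prove it.

\medskip\noindent\textbf{Theorem C.} (see Theorem \ref{thm:two}) The field $k\lau{x,y}$ is $T_2$.

\medskip\noindent\textbf{Corollary D.} (see Corollary \ref{cor:diag}) Every diagonal form of degree $d$ in more than $d^3$ variables over $k\lau{x,y,z}$ has a nontrivial zero, and this bound is sharp.

\medskip\noindent\textbf{Future directions.} Theorem B cannot be iterated, because its hypothesis concerns all systems and its conclusion only nonsingular forms. Some such hypothesis is unavoidable. Indeed, if $f$ is any form over $K_{n-1}$ and $g$ is nonsingular, then $f+x_ng$ is nonsingular, and a zero of it over $K_n$ specializes to a zero of $f$. The next step is therefore to allow singularities in Section \ref{sec:smooth}.

\medskip\noindent\textbf{Related works.} Diagonal forms over $K_2$ were treated by Choi, Dai, Lam and Reznick \cite{CDLR}. Quadratic forms over finite extensions of $K_2$ were treated in \cite{CTOP}, and over $K_3$ by Hu \cite{Hu}. We know of no earlier bound, polynomial in $d$, for nonsingular forms over $K_3$.

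Patching of points on homogeneous spaces is due to Harbater, Hartmann and Krashen \cite{HHK}. Mehmeti \cite{Meh} cuts Berkovich curves at irrational radii, and Gille and Parimala \cite{GP} use $R$-equivalence in patching. Proposition \ref{prop:patch} is modelled on two complex analytic techniques, the gluing of sprays \cite{For} and the insertion of rational curves \cite{Gou,DGX}. Lemma \ref{lem:free} is close to an estimate of Beheshti and Riedl \cite{BR}. The use of cycles of curves in Proposition \ref{prop:rc} is an idea of Graber, Harris, Mazur and Starr \cite{GHMS}.

\section{Patching along rational curves}\label{sec:patch}

\subsection{Preliminaries}
Let $R$ be a complete Noetherian local domain of dimension $n$ containing $k$. Fix a nonzero element $\pi$ of its maximal ideal, and give $A=R[1/\pi]$ the $\pi$-adic topology. It is a Banach algebra over $k\lau\pi$. Let $M$ be the compact Hausdorff space of multiplicative seminorms $\xi$ on $A$ with $|R|_\xi\le1$ and $|\pi|_\xi=1/2$. We write $\cH(\xi)$ for the completed residue field.

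A \emph{Laurent set} $W\subset M$ is given by finitely many inequalities $|g|\le r$ or $|g|\ge r$, with $g\in A$ and $r>0$. If all radii lie in $2^{\mQ}$, these define a rational domain $V$, with Banach algebra $\cO(V)$. Relaxing the radii gives a basis of neighborhoods of $W$ by such domains. An object is defined \emph{near} $W$ if it is defined over $\cO(V)$ for one of them. We use three standard facts.
\begin{itemize}
\item[(F1)] For a finite rational cover of $V$, vector bundles glue to finite projective $\cO(V)$-modules, and their augmented \v Cech complexes are exact \cite[Theorem 2.2]{Hub}, \cite[Theorem 2.7.7]{KL}.
\item[(F2)] Let $Y\subset\mA^N$ be locally closed and smooth over $\cO(V)$, let $s$ be a section, and let $p$ be a projector of $\cO(V)^N$ onto $T=s^*T_Y$. Then $y\mapsto p(y-s)$ has an analytic inverse $t\mapsto s+t+O(t^2)$. It identifies the sections close to $s$ with the small elements of $T$, over $V$ and over each rational subdomain.
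\item[(F3)] An $\cH(\xi)$-point of a smooth scheme defined near $\xi$ can be approximated by the values at $\xi$ of sections near $\xi$.
\end{itemize}
The last two are forms of the implicit function theorem. Fact (F3) also holds on the analytification of a variety over a complete field.

\subsection{Walls}
A \emph{wall} is a set $\{|g|=r\}$. Walls with radii $r_1,\dots,r_l$ are \emph{independent} if $1,\log_2r_1,\dots,\log_2r_l$ are linearly independent over $\mQ$.

\begin{lem}\label{lem:walls}
\begin{enumerate}
\item Any $n$ independent walls have empty intersection.
\item Fix a Laurent set $W$, an open cover of $W$, and finitely many independent walls. One can add walls $\{|g_j|=r_j\}$, $1\le j\le q$, preserving independence, with the following property. For any choice of one of the inequalities $|g_j|\le r_j$, $|g_j|\ge r_j$ for each $j$, the resulting subset of $W$ lies in a member of the cover.
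\end{enumerate}
\end{lem}
\begin{proof}
A point $\xi$ is a valuation centered on a quotient of $R$. Its rational rank is at most $n$ by Abhyankar's inequality, which gives (1).

For (2), cover $W$ by finitely many sets defined by strict inequalities $|g|<r$ or $|g|>r$, such that the corresponding weak inequalities define subsets of members of the cover. By compactness we may enlarge these sets slightly and make all the walls independent. Take all these walls. If a piece of $W$ as in the statement meets one of our open sets, it satisfies the corresponding weak inequalities.
\end{proof}

\subsection{The patching statement}
A \emph{smooth cone} is a smooth, locally closed, $\mathbb G_m$-stable subscheme $Y\subset\mA^N\smallsetminus0$. A \emph{curve of degree $e$} in $Y$ is a vector of binary forms
\[\gamma(\tau_0,\tau_1)=v_0\tau_0^e+\dots+v_e\tau_1^e\]
mapping $\mA^2\smallsetminus0$ to $Y$. Its \emph{ends} are $v_0$ and $v_e$. These curves form a quasi-affine scheme $\cM_e(Y)$. We call $\gamma$ \emph{free} if each of the two end maps $\cM_e(Y)\to Y$ is smooth along $\gamma$. A \emph{free chain} is a sequence of free curves, each starting where the previous one ends.

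\begin{prop}\label{prop:patch}
Let $Y$ be a smooth cone near a Laurent set $W$. Let $W_-,W_0,W_+$ be the subsets of $W$ where $|g|\le r$, $|g|=r$, $|g|\ge r$. Suppose that sections $s_\pm$ of $Y$ near $W_\pm$ are joined by a free chain near $W_0$. Then $Y$ has a section $v$ near $W$.

If the chain is a single curve of degree $e$, and a compact set $\Sigma\subset W\smallsetminus W_0$ is given, we can arrange that on $\Sigma\cap W_\pm$ the section $v$ is the $e$-th power of a unit times a section arbitrarily close to $s_\pm$.
\end{prop}
\begin{proof}
Let $\gamma_1,\dots,\gamma_m$ be the curves, of degrees $e_j$, with successive ends $w_0=s_-,\dots,w_m=s_+$. Take a small neighborhood $V$ of $W$, and radii $r_0<\dots<r_m$ in $2^{\mQ}$ close to $r$. Cutting $V$ at these values of $|g|$ gives pieces $V_0,\dots,V_{m+1}$, whose only intersections are
\[S_j=V_j\cap V_{j+1}=V\cap\{|g|=r_j\},\qquad 0\le j\le m.\]
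We may assume that $s_-$ is defined on $V_0$, that $s_+$ is defined on $V_{m+1}$, and that the chain is defined on the other pieces, which miss $\Sigma$. For $1\le j\le m$, choose a monomial $\tau_j$ in $g$ and $\pi^{\pm1}$ with $|\tau_j|<1$ on $S_{j-1}$ and $|\tau_j|>1$ on $S_j$.

Apply (F2) to $s_-\in Y$, to $\gamma_j\in\cM_{e_j}(Y)$ and to $s_+\in Y$. We get tangent modules $T_j$ over $V_j$ and charts $\sigma_j$. For small $t=(t_j)\in\bigoplus T_j$ and a large integer $l$, define sections of $Y$ on the $V_j$ by
\[u_0=\sigma_0(t_0),\qquad u_j=\sigma_j(t_j)(1,\tau_j^l)\quad(1\le j\le m),\qquad u_{m+1}=\sigma_{m+1}(t_{m+1}).\]
Put $\lambda_0=1$ and $\lambda_j=\tau_j^{le_j}$. On $S_j$, both $\lambda_j^{-1}u_j$ and $u_{j+1}$ are close to $w_j$. Let $p_j$ be a projector onto $N_j=w_j^*T_Y|_{S_j}$. By (F2) the two sections are equal if and only if
\[\Phi_l(t)_j:=p_j(\lambda_j^{-1}u_j-u_{j+1})=0.\]
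Write $\Phi_l=\Lambda+E_l$, where $\Lambda(t)_j=a_j(t_j)-b_j(t_{j+1})$, and $a_j,b_j$ are the differentials of the end maps (or the identity, on the outer pieces). Every term of $E_l$ has order at least two in $t$, or is divisible by $\tau_j^{-l}$ or $\tau_{j+1}^l$. Hence $E_l(0)\to0$, and the Lipschitz constant of $E_l$ is as small as we like on a small ball, for $l$ large.

We claim that $\Lambda:\bigoplus T_j\to\bigoplus N_j$ is surjective. Choose surjections $\cO(V_j)^h\to T_j$. By freeness they induce two surjections $\alpha,\beta:\cO(S_j)^h\to N_j$. Each of $(\alpha,0)$ and $(0,\beta)$ differs from $(\alpha,\beta)$ by an elementary automorphism of $\cO(S_j)^{2h}$. So some automorphism carries $(\alpha,0)$ to $(\beta,0)$. Use these automorphisms to glue the trivial bundles of rank $2h$ on the $V_j$. By (F1) the \v Cech differential of the glued bundle is surjective, and $\Lambda$ is a quotient of it. This proves the claim.

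The map $\Lambda$ does not depend on $l$. The open mapping theorem and successive approximation therefore give a zero $t$ of $\Phi_l$ for large $l$, tending to $0$ with $1/l$. The sections $\lambda_0\cdots\lambda_{j-1}u_j$ then agree on the overlaps and define $v$. The last assertion follows from this formula.
\end{proof}

\section{Nonsingular forms in any dimension}\label{sec:smooth}

The goal of this Section is the following precise form of Theorem B.

\begin{thm}\label{thm:reduction}
Let $n,d\ge2$ and suppose that $K_{n-1}$ is $T_i$. Put
\[L=2n-1,\qquad P=(2d)^{n-1}d^{\,i+1},\qquad\kappa=P+n+L^2.\]
Over a finite extension $K$ of $K_n$, every nonsingular form $f$ of degree $d$ in $N\ge L\kappa+d^{2n-2}$ variables has a nontrivial zero.
\end{thm}

\subsection{The local fields}
Let $R$ be the normalization of $k\pow{x_1,\dots,x_n}$ in $K$. We may assume that $f$ has coefficients in $R$. Choose a nonzero nonunit $\pi\in k\pow{x_1,\dots,x_n}$ divisible in $R$ by the discriminant of $f$, and use the notation of Section \ref{sec:patch}. Then $f$ is nonsingular over every residue field of $A$.

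\begin{lem}\label{lem:local}
Every $\cH(\xi)$ is $T_{i+1}$.
\end{lem}
\begin{proof}
The property passes to finite extensions, so assume $K=K_n$. After a linear change of coordinates, Weierstrass division by the powers of $\pi$ shows that $k\pow{x_1,\dots,x_{n-1}}[x_n]$ is dense in $R$. Thus a residue field $E$ of this ring is dense in $\cH(\xi)$. By Cohen's structure theorem, $E$ has transcendence degree at most one over some $K_j$ with $j\le n-1$. The field $K_j$ is $T_i$, since zeros over $K_{n-1}$ specialize to $K_j$. So $E$ is $T_{i+1}$.

Over a complete valued field, a proper morphism has closed image on rational points \cite{MB}. The systems of given degrees with a nontrivial zero therefore form a closed set. In the required range this set contains the dense set of systems over $E$.
\end{proof}

\subsection{Good tuples}
Here we work over a geometric point of $\operatorname{Spec}A$. A tuple of vectors $(v_1,\dots,v_j)$ is \emph{regular} if the partial derivatives of $f$, evaluated at $t_1v_1+\dots+t_jv_j$, span all forms of degree $d-1$ in the $t$'s. A regular tuple is linearly independent, and its subtuples are regular.

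\begin{lem}\label{lem:free}
The nonregular $L$-tuples form a closed cone of codimension greater than $L\kappa$ in $(\mA^N)^L$.
\end{lem}
\begin{proof}
The space of forms of degree $d-1$ in $L$ variables has dimension $D\le d^{2n-2}$. For a nonzero functional $\lambda$ on it, consider the cone of tuples for which $\lambda$ kills all the partial derivatives. Its dimension is upper semicontinuous in $[\lambda]$ and constant on $\mathrm{GL}_L$-orbits. The representation is irreducible, so every orbit closure in $\mP^{D-1}$ contains evaluation at $(1,0,\dots,0)$. For this functional the cone is $\{v_1=0\}$, because $f$ is nonsingular. Hence all these cones have codimension at least $N$, and their union has codimension at least $N-D+1$.
\end{proof}

For a subspace $U$ of dimension $j\le L$, let $\beta(U)$ be the codimension in $(\mA^N)^{L-j}$ of the cone of tuples that complete a basis of $U$ to a nonregular $L$-tuple. The empty set has infinite codimension.

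\begin{defin}
A tuple of at most $L$ vectors is \emph{good} if it is linearly independent and every subspace $U$ of its span satisfies $\beta(U)>(L-\dim U)\kappa$.
\end{defin}

The empty tuple is good by Lemma \ref{lem:free}, and good tuples are regular. Goodness is an open condition over $A$, by semicontinuity of the dimension of cones and properness of Grassmannians.

\begin{lem}\label{lem:good}
Let $v$ be a good tuple of length less than $L$. The vectors $w$ such that $(v,w)$ is not good form a closed cone $B(v)$ of codimension greater than $P+n$.
\end{lem}
\begin{proof}
The span $U$ of $v$ has codimension greater than $P+n$, so consider $w\notin U$. A subspace of $U+\langle w\rangle$ not contained in $U$ has the form $U'+\langle w+u\rangle$, with $U'\subset U$ and $u\in U$. Fix $U'$, of dimension $j$. Let $\Xi$ be the set of $w'\notin U'$ with $\beta(U'+\langle w'\rangle)\le(L-j-1)\kappa$. Then
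\[\operatorname{codim}\Xi+(L-j-1)\kappa\ge\beta(U')>(L-j)\kappa,\]
so $\operatorname{codim}\Xi>\kappa$. The pairs $(U',u)$ depend on at most $L^2$ parameters.
\end{proof}

\subsection{Configurations}
A \emph{configuration of level $\ell$} is a good tuple $v$, divided into $\ell$ blocks of one or two vectors, such that $f$ vanishes on every subspace spanned by one vector from each block. For $\ell\le n-1$, let $Y(v)$ be the scheme of vectors $w$ such that $(v,\{w\})$ is a configuration of level $\ell+1$.

Outside $B(v)$, the equations of $Y(v)$ are coefficients of $f(\sum t_av_a+tw)$: those of the monomials that are divisible by $t$ and involve at most one variable from each block. There are at most $(2d)^\ell$ of them, and they are forms in $w$ of degrees between $1$ and $d$. The differential of $f(\sum t_av_a+tw)$ in the direction $w'$ is
\[t\sum_jw'_j\,(\partial_jf)\Bigl(\sum t_av_a+tw\Bigr).\]
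Since $(v,w)$ is regular, this takes every value divisible by $t$. So $Y(v)$ is a smooth cone, over any base on which $v$ is defined.

Suppose now that $\ell\le n-2$, $s\in Y(v)$ and $w\in Y(v,\{s\})$. Then $\tau_0s+\tau_1w$ is a \emph{free} line in $Y(v)$. It lies in $Y(v)$ because goodness passes to subspaces. Near this line, the first end map of $\cM_1(Y(v))$ is the smooth family of the $Y(v,\{s\})$, and the second end map is smooth by symmetry.

\begin{prop}\label{prop:induction}
Let $0\le\ell\le n-1$, and let $W$ be a Laurent set contained in $\ell$ independent walls. Near $W$, let $v$ be a configuration of level $\ell$, and let $B\subset\mA^N$ be a closed cone whose fibers have codimension greater than $P+n-1-\ell$. Then $Y(v)\smallsetminus B$ has a section near $W$.
\end{prop}
\begin{proof}
Let $\xi\in W$. Over $\cH(\xi)$, choose a subspace of dimension $P+1$ meeting $B\cup B(v)$ only at $0$. By Lemma \ref{lem:local}, the equations of $Y(v)$ have a nontrivial zero in it. By (F3), $Y(v)\smallsetminus B$ has a section near $\xi$.

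Using Lemma \ref{lem:walls}, cut $W$ along new independent walls so that there is a section near every piece. If $\ell=n-1$, the new walls miss $W$. The pieces are then disjoint and we are done.

For $\ell<n-1$ we use descending induction on $\ell$, and remove the new walls one at a time. By Proposition \ref{prop:patch}, it suffices to join two sections $s_\pm$ of $Y(v)\smallsetminus B$ by a free chain near a Laurent set $W_0$ contained in $\ell+1$ independent walls.

For a section $s$ missing $B$, the cone $B+\langle s\rangle$ is closed, and its codimension is at least that of $B$ minus one. If $w$ lies outside it, the line through $s$ and $w$ misses $B$. The induction hypothesis and Lemma \ref{lem:good} give, near $W_0$, first a section
\[w_1\in Y(v,\{s_-\})\smallsetminus\bigl((B+\langle s_-\rangle)\cup B(v,s_+)\bigr).\]
Then $(v,\{w_1,s_+\})$ is a configuration of level $\ell+1$, and we get a section
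\[w_2\in Y(v,\{w_1,s_+\})\smallsetminus\bigl((B+\langle w_1\rangle)\cup(B+\langle s_+\rangle)\bigr).\]
The three lines joining $s_-,w_1,w_2,s_+$ in this order form a free chain in $Y(v)\smallsetminus B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Take $\ell=0$, $W=M$ and $B=\{0\}$. Since $\cO(M)=A$, we obtain a unimodular zero of $f$ in $A^N$.
\end{proof}

\section{Arbitrary systems in two variables}\label{sec:two}

\begin{thm}\label{thm:two}
The field $K=k\lau{x,y}$ is $T_2$.
\end{thm}

Fix forms of degrees $d_j$ in $N>\sum d_j^2$ variables over $R=k\pow{x,y}$. Let $E$ be the field generated over $k$ by their coefficients, and let $X\subset\mP^{N-1}_E$ be their zero scheme. We may assume $E\ne k$. Choose a transcendence basis $\varphi=(\varphi_1,\dots,\varphi_m)$ among the coefficients, and identify $E_0=k(\varphi)$ with $k(\mP^m)$. Let $\mathcal X\to\mP^m$ be a projective model of the Weil restriction $\operatorname{Res}_{E/E_0}X$. It suffices to lift $\varphi\in\mP^m(K)$ to $\mathcal X(K)$.

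We first find one rationally connected family mapping to $\mathcal X$, to which all polynomial approximations of $\varphi$ lift. We then deform such a lift by patching.

\subsection{Test surfaces}
A \emph{test of type $(g_1,g_2)$}, with $g_i\ge2$, is defined over an algebraically closed extension of $k$. It consists of smooth connected projective curves $C_i$ of genus $g_i$, line bundles $L_i$ of degree $3g_i$, and a nonzero
\[c\in H^0(C_1\times C_2,L_1\boxtimes L_2)^{m+1},\]
viewed as a rational map to $\mP^m$. The tests of a given type form an irreducible family.

\begin{defin}
Let $Z\to\mP^m$ be a projective $k$-scheme with a fixed ample class. A \emph{$b$-lift} of a test is a rational map $C_1\times C_2\dashrightarrow Z$ over $c$, of degree at most $bg_1$ on a general curve $C_1\times\{y\}$ and at most $bg_2$ on a general curve $\{x\}\times C_2$. We call $Z$ \emph{admissible} if, for some $b$, every test has a $b$-lift.
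\end{defin}

We will often replace the $C_i$ by connected nodal curves with $H^1(L_i)=0$. Such data, including $c$, can be smoothed to a test. By properness, a lift of this test specializes to a lift on each product of components $D_1\times D_2$ on which $c\ne0$. Over the generic point of $D_1$, semistable reduction gives a map of the same total degree from the second nodal curve, with trees of rational curves inserted. In particular, for fixed $D_1$ the degrees on the $D_2$ add up to at most the original degree, and symmetrically. The same argument shows that if the generic test has a $b$-lift, then so does every test of that type.

\begin{lem}\label{lem:tsen}
The scheme $\mathcal X$ is admissible.
\end{lem}
\begin{proof}
Put $r=[E:E_0]$. Expanding in a basis of $E/E_0$, we get $r$ forms of each degree $d_j$ in $rN$ variables. After clearing denominators, their coefficients are forms of some degree $a$ on $\mP^m$. For a generic test, look for a solution in $H^0(L_1^h\boxtimes L_2^h)^{rN}$. By Riemann--Roch there are more unknowns than equations as soon as
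\[N(h-1)^2>\sum(d_jh+a)^2.\]
This holds for some $h$ independent of the test, so there is a nonzero solution.

Let $F$ be the function field of the test surface. We check that $E\otimes_{E_0}F$ is a field. Let $S$ be the normalization of $\mP^m$ in $E$. Since $L_1\boxtimes L_2$ separates points, the tuples $(c,p,z,p',z')$, with $p\ne p'$ and $z,z'\in S$ above $c(p),c(p')$, form an irreducible variety. For generic $c$, the square of the pullback of $S$ is therefore irreducible over a dense open set. So this pullback is geometrically irreducible at the generic point, as required.

Our solution thus gives a point of $X(E\otimes_{E_0}F)$, that is, a lift to $\mathcal X$. Its coordinates are fixed polynomials in $c$ and the solution, which gives the degree bound.
\end{proof}

\begin{lem}\label{lem:select}
Let $(Z_t)_{t\in T}$ be the fibers of a closed subset of $T\times Z$, with $T$ projective over $k$. Suppose that for some $b$, and for a set of integers $G$ cofinal for divisibility, the generic test of type $(G,G)$ has a $b$-lift to some geometric fiber $Z_t$. Then $Z_t$ is admissible for some $t\in T(k)$.
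\end{lem}
\begin{proof}
By specialization, every test of type $(G,G)$ has a $b$-lift to some fiber. Fix $(g_1,g_2)$, and take $G$ to be a large multiple of both. Degenerate $C_i$ to a chain of $G/g_i$ independent generic curves of genus $g_i$, with generic line bundles of degree $3g_i$, and take $c$ generic. We obtain one geometric point $t$ and lifts to $Z_t$ on all the products of components. By the bounds on the sums of the degrees, at least half of these are $4b$-lifts.

If $G$ is large, we can select $\dim T+1$ of these products, no two in equal or adjacent rows or columns. Sections of $L_i$ on nonadjacent components can be prescribed independently, so the selected tests are independent generic tests. Since $k(t)$ has transcendence degree at most $\dim T$, one of them is still generic over $k(t)$. Hence \emph{every} test of type $(g_1,g_2)$ has a $4b$-lift to this $Z_t$.

Let $T(g_1,g_2)$ be the set of $t$ such that all tests of this type have a $16b$-lift to $Z_t$. It is constructible, since such lifts form a bounded family, and it is stable under specialization. So it is closed. Given finitely many types, apply the previous paragraph to $(g,g)$ for a large common multiple $g$. Then repeat the argument with the single fiber so obtained. This shows that any finitely many of the $T(g_1,g_2)$ meet. As $T$ is Noetherian, they all meet.
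\end{proof}

\subsection{A rationally connected family}

\begin{prop}\label{prop:rc}
There is a smooth admissible variety $\widetilde Z$, mapping to $\mathcal X$ over $\mP^m$, whose geometric generic fiber over $\mP^m$ is a disjoint union of rationally connected varieties.
\end{prop}
\begin{proof}
Let $Z\subset\mathcal X$ be a minimal admissible closed subset. It dominates $\mP^m$, and it is irreducible by Lemma \ref{lem:select} with $T$ finite. Taking for $T$ a linear system on $Z$, the same lemma gives:
\begin{itemize}
\item[$(*)$] for fixed $b,l$ and all sufficiently divisible $g$, no $b$-lift of the generic test of type $(g,g)$ lies in a proper subvariety of $Z$ of degree at most $l$.
\end{itemize}
Choose a resolution $\widetilde Z\to Z$ on which the maximal rationally connected fibration relative to $\mP^m$ is a morphism $q:\widetilde Z\to Q$, with $Q$ projective \cite[IV.5]{Ko96}. By $(*)$, the lifts of these generic tests lift further to $\widetilde Z$, and their degrees grow by a bounded factor. So $\widetilde Z$ is admissible. We assume that $\nu=\dim Q>m$ and contradict $(*)$. The constants $b_1,b_2,b_3$ below do not depend on $g$.

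\emph{Chords.} Take a generic test of type $(g,g)$, defined over an algebraically closed field $k_0$. Attach $g$ copies of $\mP^1$ to $C_2$, each at two points $y_j,y_j'$, all these points being independent and generic over $k_0$. Attach $2g$ further copies at one point each. Give $L_2$ degree one on the new components. The resulting curve has genus $2g$ and degree $6g$, its line bundle has no $H^1$, and all sections extend to it. Do the same to $C_1$.

By smoothing and specializing, we get a lift $s$ of our test to $\widetilde Z$ whose degrees are $O(g)$. Put $\sigma=q\circ s$, and let $x$ be the generic point of $C_1$. The limit curve in $Q$ over $x$ has total degree at most $b_1g$. Put $b_2=2b_1$. Let $\Gamma\subset Q\times Q$ be the set of pairs lying on a connected tree of rational curves of degree at most $b_2$, whose projection to $\mP^m$ has degree at most one. It is closed, by properness of the spaces of stable maps. Each chord projects to a line, so
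\begin{equation}\label{eq:chord}
(\sigma(x,y_j),\sigma(x,y_j'))\in\Gamma\quad\text{for at least $g/2$ values of $j$.}
\end{equation}

\emph{Rigidity.} Put $b_3=20\nu(b_1+1)$. Let $B\subset Q$ be the union of the rational curves of degree at most $b_3$ contained in fibers of $Q\to\mP^m$. The components of the geometric generic fiber are not uniruled \cite[Corollary 1.4]{GHS}, so $B$ is a proper closed subset. By $(*)$, we may assume that the image of $\sigma$ is not contained in $B$.

Let $C\to\mP^m$ be a curve of positive genus. Consider a lift to $Q$ of degree $D$, and $u$ points of $C$ that it maps outside $B$. If $2(D+1)/u\le b_3$, this lift is isolated among the lifts with the same values at these points. This is the bend-and-break lemma of Miyaoka and Mori \cite[Proposition 3.5]{Deb}, applied on $Q\times_{\mP^m}C$, where every rational curve lies in a fiber. We draw two consequences.

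First, let $z\notin B$. If $z'\in\Gamma_z\smallsetminus B$ and $z'\ne z$, then $z$ and $z'$ lie on a section of degree at most $b_2$ over the line joining their images. Over a given line there are only finitely many such sections through $z$: pull back to an elliptic double cover and take $u=1$. Hence
\begin{equation}\label{eq:dim}
\dim(\Gamma_z\smallsetminus B)\le m\qquad(z\notin B).
\end{equation}

Second, take $u=\lfloor g/4\nu\rfloor$, with $g$ large. The space of lifts of $c(x,\cdot)$ then has dimension at most $u\nu\le g/4$ at $\sigma(x,\cdot)$. So $\sigma(x,\cdot)$ is defined over an extension of $k_0(C_1)$ of transcendence degree at most $g/4$. One of the pairs $(y_j,y_j')$ in \eqref{eq:chord} remains generic over this extension. Together with the symmetric argument, this shows that, identically,
\[(\sigma(x,y),\sigma(x,y'))\in\Gamma,\qquad(\sigma(x,y),\sigma(x',y))\in\Gamma.\]

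\emph{Conclusion.} By the second relation and \eqref{eq:dim}, for general $y$ the curve $\sigma(C_1\times\{y\})$ lies in an irreducible variety $W_y$ of dimension at most $m$, whose degree is bounded independently of $g$. By the first relation, the image of $(W_y\times W_{y'})\cap\Gamma$ in $\mP^m\times\mP^m$ contains the curve $x\mapsto(c(x,y),c(x,y'))$. The values of such a curve can be prescribed at $g$ points. As $c$ is generic, for $g$ large and $y,y'$ general it lies in no hypersurface of bounded degree. The intersection therefore has dimension $2m$, which means that $W_y\times W_{y'}\subset\Gamma$.

Fix a general $y$ and a point $z\in W_y\smallsetminus B$, and let $y'$ vary. The image of $\sigma$ lies in $\Gamma_z$. By \eqref{eq:dim} it lies in a subvariety of bounded degree and of dimension at most $m<\nu$. This contradicts $(*)$.
\end{proof}

Replacing $\widetilde Z$ by $\widetilde Z\times\mP^1$, we may assume that its fibers have positive dimension. Embed it in $\mP^m\times\mP^h$. Choose $U=\{\delta\ne0\}\subset\mA^m$ over which it is smooth, with fibers that are disjoint unions of rationally connected varieties. Let $Y\subset U\times\mA^{h+1}$ be the corresponding smooth cone.

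\begin{lem}\label{lem:approx}
Every $\psi\in k\pow x[y]^m$ lifts to a point of $\widetilde Z$ over $k\lau x(y)$.
\end{lem}
\begin{proof}
Let $e\ge2$ bound the degree of $\psi$ in $y$, and let $l\ge2$. The truncation of $(1,\psi)$ modulo $x^l$ is a vector of sections of $\cO(l,e)$ on $\mP^1\times\mP^1$. Attach to $(\mP^1,\cO(e))$ a curve of genus $e$ with a line bundle of degree $2e$, and do likewise for $l$. This is a degeneration of a test of type $(l,e)$. So the truncation has a lift whose degree in $y$ is bounded independently of $l$.

Nonzero polynomial vectors of this degree that lift $\psi$ form a projective scheme over $k\pow x$. It has points modulo every power of $x$, so it has a point by Greenberg's theorem \cite{Gre}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
After a linear change of coordinates, $\pi=y\,\delta(\varphi)$ is regular in $y$. We use the notation of Section \ref{sec:patch}, with $n=2$. Let $\mathcal K$ be the compact subset of $Y^{\mathrm{an}}_{k\lau\pi}$ consisting of the points $(a,z)$ with $|a|\le1$, $|\delta(a)|\ge1/2$ and $|z|=1$, for the maximum norms.

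Call a curve in a fiber of $Y$ \emph{very free} if the pullback of the tangent bundle of the fiber of $\widetilde Z$ is ample. At such a curve the two-end map $\cM_e(Y)\to Y\times_UY$ is smooth. Indeed its composite with the projection to $\widetilde Z\times_U\widetilde Z$ is smooth, and rescaling $\tau_0,\tau_1$ multiplies the ends by arbitrary $e$-th powers. In particular very free curves are free.

\begin{lem}\label{lem:uniform}
There are $e\ge1$ and $0<\varepsilon,\eta<1/2$ with the following properties, for every complete extension $H$ of $k\lau\pi$ and every $(a,z)\in Y(H)$ lying in $\mathcal K$.
\begin{enumerate}
\item If $z'\in Y_a(H)$ and $|z'-z|<\varepsilon$, then $z$ and $z'$ are the ends of a very free curve of degree $e$ over $H$.
\item If $a'\in H^m$ and $|a'-a|<\eta$, there is $z'\in Y_{a'}(H)$ with $|z'-z|<\varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Over a large field, such as $H$, every rational point of a smooth projective rationally connected variety lies on a very free rational curve defined over that field \cite{Ko99}, \cite[Theorem 23]{Ko04}. Compose a curve starting at $z$ with $(\tau_0^2+\tau_1^2,\tau_0\tau_1)$. Both ends are then equal to $z$.

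By (F3), the points of $(Y\times_UY)^{\mathrm{an}}$ that are the ends of a very free curve of a given degree, over their own residue field, form an open set. Finitely many of these open sets cover the diagonal of $\mathcal K$. Composing with power maps, we may take the same degree $e$ for all of them. Compactness gives (1). The same openness and compactness argument, applied to the smooth map $Y\times Y\to Y\times U$, gives (2).
\end{proof}

By Weierstrass division, choose $\psi\in k\pow x[y]^m$ congruent to $\varphi$ modulo $\pi^l$, where $2^{-l}<\eta$. Both $\varphi$ and $\psi$ lie in $U(A)$. The ring $A$ is a principal ideal domain. By Lemma \ref{lem:approx} and properness, $Y_\psi$ therefore has a section $s$ over $A$.

Call $z\in Y_\varphi(\cH(\xi))$ \emph{close} if $|z-s(\xi)|<\varepsilon|s(\xi)|$. By Lemma \ref{lem:uniform}(2) and (F3), near every $\xi$ there is a section of $Y_\varphi$ all of whose values are close. Cut $M$ along independent walls so that each piece has such a section. Since $n=2$, the walls are pairwise disjoint.

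We remove the walls one at a time, maintaining the following condition: on the remaining walls, the values of our sections are close vectors multiplied by $e$-th powers. Let $s_\pm$ be two sections to be patched along a part $W_0$ of a wall. At each point of $W_0$ they are the ends of a very free curve of degree $e$, by Lemma \ref{lem:uniform}(1) and a rescaling of $\tau_0,\tau_1$. The scheme of such curves is smooth, so by (F3) they exist locally on $W_0$. Further independent walls miss $W_0$, so by Lemma \ref{lem:walls} such a curve exists near all of $W_0$. Proposition \ref{prop:patch} now patches $s_\pm$, and its last assertion preserves our condition.

In the end we get a point of $Y_\varphi(A)$, and hence a lift of $\varphi$ to $\mathcal X(K)$.\qed

\section{Three variables}

\begin{thm}\label{thm:three}
Over a finite extension of $k\lau{x,y,z}$, every nonsingular form of degree $d$ in at least $25d^5$ variables has a nontrivial zero.
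\end{thm}
\begin{proof}
The case $d=1$ is clear. For $d\ge2$, Theorem \ref{thm:two} allows us to apply Theorem \ref{thm:reduction} with $n=3$ and $i=2$. Then $L=5$ and $\kappa=4d^5+28$, and
\[L\kappa+d^4=20d^5+d^4+140\le25d^5.\qedhere\]
\end{proof}

\begin{cor}\label{cor:diag}
Every diagonal form of degree $d$ in more than $d^3$ variables over $k\lau{x,y,z}$ has a nontrivial zero. This fails for some diagonal form in $d^3$ variables.
\end{cor}
\begin{proof}
We may assume that the coefficients are nonzero power series. After a linear change of coordinates, each is a unit times a Weierstrass polynomial in $z$. Units are $d$-th powers, so the form is equivalent to one over $k\lau{x,y}(z)$. This field is $T_3$ by Theorem \ref{thm:two}. The form $\sum_{0\le a,b,c<d}x^ay^bz^cX_{abc}^d$ has no nontrivial zero, since its nonzero terms have distinct lexicographic valuations.
\end{proof}

\begin{thebibliography}{99}
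\bibitem{BR} R. Beheshti and E. Riedl, Linear subspaces of hypersurfaces, \emph{Duke Math. J.} 170 (2021).
\bibitem{CDLR} M. D. Choi, Z. D. Dai, T. Y. Lam and B. Reznick, The Pythagoras number of some affine algebras and local algebras, \emph{J. Reine Angew. Math.} 336 (1982).
\bibitem{CTOP} J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in \emph{Algebra, arithmetic and geometry (Mumbai, 2000)}, 2002.
\bibitem{Deb} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.
\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, Algebraic approximation and Oka maps for rationally connected fibrations, arXiv:2609.11883.
\bibitem{For} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.
\bibitem{GP} P. Gille and R. Parimala, A local-global principle for twisted flag varieties, arXiv preprint, 2023.
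\bibitem{Gou} A. Gournay, A Runge approximation theorem for pseudo-holomorphic maps, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{GHMS} T. Graber, J. Harris, B. Mazur and J. Starr, Rational connectivity and sections of families over curves, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).
\bibitem{GHS} T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{Gre} M. J. Greenberg, Rational points in Henselian discrete valuation rings, \emph{Publ. Math. IH\'ES} 31 (1966).
\bibitem{HHK} D. Harbater, J. Hartmann and D. Krashen, Applications of patching to quadratic forms and central simple algebras, \emph{Invent. Math.} 178 (2009).
\bibitem{Hu} Y. Hu, The Pythagoras number and the $u$-invariant of Laurent series fields in several variables, \emph{J. Algebra} 426 (2015).
\bibitem{Hub} R. Huber, A generalization of formal schemes and rigid analytic varieties, \emph{Math. Z.} 217 (1994).
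\bibitem{KL} K. S. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: foundations, \emph{Ast\'erisque} 371 (2015).
\bibitem{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Ko99} J. Koll\'ar, Rationally connected varieties over local fields, \emph{Ann. of Math.} 150 (1999).
\bibitem{Ko04} J. Koll\'ar, Specialization of zero cycles, \emph{Publ. Res. Inst. Math. Sci.} 40 (2004).
\bibitem{Lang} S. Lang, On quasi algebraic closure, \emph{Ann. of Math.} 55 (1952).
\bibitem{Meh} V. Mehmeti, Patching over Berkovich curves and quadratic forms, arXiv:1711.00341.
\bibitem{MB} L. Moret-Bailly, An extension of Greenberg's theorem to general valuation rings, \emph{Manuscripta Math.} 139 (2012).
\end{thebibliography}
\end{document}
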